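# Deligne's conjecture for the even symmetric powers of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's conjecture on the critical values of $L(s,\mathrm{Sym}^{2r}E)$ for every elliptic curve $E/\mathbb Q$. The conjecture for symmetric powers was known for modular forms of weight at least 5. In weight 2 the available methods require the non-vanishing of central $L$-values. We obtain it from a Burger–Sarnak principle for Fourier–Jacobi periods, following an idea of H. Peng.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve, and let $V_E$ be the covolume of the period lattice of a non-zero invariant differential defined over $\mathbb Q$. The function $L(s,\mathrm{Sym}^{2r}E)$ has critical points only when $r$ is odd. They are $s=r$ and $s=r+1$, and the functional equation exchanges them. Deligne's conjecture [De, §7] predicts that

$$\frac{L(r+1,\mathrm{Sym}^{2r}E)}{\pi^{r+1}}\Big(\frac{\pi}{V_E}\Big)^{r(r+1)/2}\in\mathbb Q\qquad(r\text{ odd}).\tag{1.1}$$

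This explicit form is in Martin–Watkins [MaW, §2.1], who tested it numerically.

**Theorem 1.** *Let $E/\mathbb Q$ be an elliptic curve without complex multiplication. Let $K=\mathbb Q(\sqrt{-D})$ be an imaginary quadratic field, with quadratic character $\varepsilon$. For every $r\ge1$,*

$$\frac{L(r+1,\mathrm{Sym}^{2r}E\otimes\varepsilon^{r+1})}{(\pi\sqrt D)^{r+1}}\Big(\frac{\pi}{V_E}\Big)^{r(r+1)/2}\in\mathbb Q^\times .$$

For CM curves, (1.1) is a classical statement about Hecke characters. So (1.1) holds for all elliptic curves over $\mathbb Q$.

### Previous results

Deligne's conjecture for the symmetric square of a modular form is due to Zagier and Sturm. Garrett–Harris, Morimoto and Chen treated further small powers, under lower bounds on the weight. The best general result is due to S.-Y. Chen [Ch, Theorem A], surveyed in [Ha2]. He proves the conjecture for all symmetric powers of newforms of **weight at least 5**. To my knowledge, for $r\ge3$ not even the algebraicity of (1.1) was known for non-CM curves.

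Chen's restriction comes from his cross-ratio theorem [Ch, Theorem 1.2]. It needs gaps between the archimedean parameters, so that non-central critical values are available. Related formulas of Grobner–Lin [GL, Theorems A and B] assume the non-vanishing of central values when the weight is not sufficiently regular. Even the non-vanishing of a single character twist is known in general only up to $\mathrm{GL}_4$ over $\mathbb Q$ [RY].

Our main tool is a cross-ratio theorem with no gap condition and no auxiliary hypothesis. The following is a special case of Theorem 4.2.

**Theorem 2.** *Let $\Pi,\Pi',\Sigma,\Sigma'$ be isobaric sums of conjugate self-dual cuspidal representations of general linear groups over $K$. Suppose that $\Pi_\infty\cong\Pi'_\infty$ has parameter $\bigoplus(z/\bar z)^{a_i}$ with distinct $a_i\in\mathbb Z$. Suppose that $\Sigma_\infty\cong\Sigma'_\infty$ has parameter $\bigoplus(z/\bar z)^{b_j}$ with distinct $b_j\in\frac12+\mathbb Z$. If the four values below are non-zero, then*

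$$\frac{L^S(\frac12,\Pi\times\Sigma)\,L^S(\frac12,\Pi'\times\Sigma')}{L^S(\frac12,\Pi\times\Sigma')\,L^S(\frac12,\Pi'\times\Sigma)}$$

*is algebraic and $\mathrm{Aut}(\mathbb C/K)$-equivariant.*

### Method

To bound Selmer groups, Peng [Pe] constructs an auxiliary cuspidal representation with prescribed local components and a non-zero Rankin–Selberg central value. He obtains it from a Burger–Sarnak principle (cf. [BS], [Pr]) for Fourier–Jacobi periods. He then adds it as an isobaric summand, to reach the case $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$.

We apply this idea to periods. In §2 we run the argument with an Eisenstein series, which gives simultaneous non-vanishing against any finite list of tempered representations. The auxiliary representation has one archimedean parameter at $0$ and the others far away. It therefore serves as a substitute for a character twist.

In §§3–5 we use it to compare periods. The induction on symmetric powers in §7 is modelled on Chen's. It requires a tensor product, which we construct over a suitable totally real field by Taylor's potential automorphy method (§6). We descend to $\mathbb Q$ by Brauer–Solomon induction.

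This descent uses the fact that the values in Theorem 1 are non-zero. **The odd symmetric powers, whose critical values are central, are not settled here.**

In §5 we use the endoscopic classification of generic representations of unitary groups (Mok, [KMSW]). Its last outstanding ingredient, the twisted weighted fundamental lemma, is the subject of the recent preprint [HD].

Throughout, $S$ is a sufficiently large finite set of places and $\mathbf e$ is the standard additive character. We use solvable base change and automorphic induction (Arthur–Clozel) freely.

## 2. Auxiliary representations

Let $F$ be totally real, let $m\ge1$, and let $v_0\mid2$ be a place of $F$. Let $F'/F_{v_0}$ be the unramified extension of degree $2m+1$. The group $U^1_{F'}/U^2_{F'}$ is a Galois-equivariant quotient of $F'^\times$, isomorphic to the residue field. So it has a quadratic character $\kappa$ with $2m+1$ distinct conjugates. Put

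$$\phi_0=\mathrm{Ind}\,\kappa\otimes\det(\mathrm{Ind}\,\kappa):W_{F_{v_0}}\to \mathrm{SO}_{2m+1}(\mathbb C).$$

Inertia acts through $2m+1$ distinct characters of order at most 2, which Frobenius permutes cyclically. Hence $\phi_0$ is irreducible, and remains so modulo every odd prime.

**Proposition 2.1.** *There is a constant $C(m)$, independent of $F$, with the following property. Let $\tau_1,\dots,\tau_k$ be everywhere tempered cuspidal representations of general linear groups over $F$, of total rank at most $m$. Let $x_1>\dots>x_m>x_{m+1}=0$ be integers with $x_i-x_{i+1}\ge C(m)$. Let $T_0\not\ni v_0$ be a finite set of finite places. Then there are a finite order Hecke character $\eta$ and a self-dual cuspidal representation $X$ of $\mathrm{GL}_{2m+1}(\mathbb A_F)$ such that:*

1. *at each real place, the parameter of $X$ restricted to $\mathbb C^\times$ is $1\oplus\bigoplus_i(z/\bar z)^{\pm x_i}$;*
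2. *$X$ is unramified on $T_0$, and $X_{v_0}$ has parameter $\phi_0$;*
3. *$L^S(\frac12,X\times\tau_i\eta)\neq0$ for all $i$.*

*Proof.* Remove repetitions and add characters, so that the $\tau_i$ are distinct and of total rank $m$. Choose $\eta$ with $\eta^4$ ramified at a place where all $\tau_i$ are unramified. Put $\tau=\boxplus_i\tau_i\eta$.

Let $G=\mathrm{Sp}_{2m}$, with metaplectic cover $\tilde G$, Siegel parabolic $P=\mathrm{GL}_m\ltimes N_P$ and maximal unipotent subgroup $U$. Let $\omega$ be the Weil representation on $\mathcal S(\mathbb A_F^m)$, with theta series $\theta_\phi$. Let $\gamma$ be the genuine character of the cover of $\mathrm{GL}_m$ that occurs in the formulas for $\omega$. Put $I(s)=\mathrm{Ind}(\gamma^{-1}\tau|\det|^s)$.

The Eisenstein series $\mathrm{Eis}(f,s)$ is holomorphic at $s=0$ [MW, IV.1.11]. By the choice of $\eta$, no non-trivial Weyl element fixes its cuspidal datum. The constant term therefore shows that $f\mapsto\mathrm{Eis}_f:=\mathrm{Eis}(f,0)$ is injective.

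*Step 1: local theory.* Let $\mathcal M_m\subset\mathrm{GL}_m$ be the mirabolic subgroup. Since $\mathrm{GL}_m$ is transitive on non-zero vectors, the representation $\gamma^{-1}\omega_v|_P$ on $L^2(F_v^m)$ is unitarily induced from a character of $\mathcal M_mN_P$. The restriction $\tau_v|_{\mathcal M_m}$ contains the representation unitarily induced from a generic character [JS, I, §3]. Induction in stages gives

$$\omega_v\,\hat\otimes\, I_v(0)\cong\mathrm{Ind}_P^G(\gamma^{-1}\omega_v\otimes\tau_v)\supset L^2(U\backslash G,\mathbf e_U)\tag{2.1}$$

for a generic character $\mathbf e_U$.

Let $T$ consist of $T_0$, $v_0$ and the real places. For $v\in T$ choose a self-adjoint idempotent $h_v$ as follows.

- For $v\in T_0$, take the normalized characteristic function of $G(\mathcal O_v)$.
- For $v$ real, take a normalized diagonal $K_v$-finite matrix coefficient of the $\mathbf e_U$-generic discrete series with infinitesimal character $(x_i)$.
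- For $v=v_0$, do the same with the $\mathbf e_U$-generic supercuspidal representation whose local lift is $\phi_0$. This exists by [JSo].

Generic square-integrable representations occur discretely in $L^2(U\backslash G,\mathbf e_U)$; for real groups see [Wa, Ch. 15]. So each $h_v$ acts non-trivially on (2.1). Put $h=\bigotimes_{v\in T} h_v$, and choose $K$-finite vectors with $w:=h\cdot(\phi_T\otimes f_T)\ne0$.

*Step 2: convergence.* The real parts of the cuspidal exponents of $\theta_\phi$ and $\mathrm{Eis}_f$ are bounded in terms of $m$. By [MW, I.4.1], both functions are $O(\prod_v\|g_v\|_v^{A})$, with $A$ depending only on $m$. By [Mi], for real $v$ the function $h_v$ decays faster than any given power of $\|g\|$ once the gaps $x_i-x_{i+1}$ are large enough. We choose $C(m)$ accordingly. Then

$$\Psi(y,y')=\int_{G(F_T)}h(g)\,\theta_\phi(yg)\,\mathrm{Eis}_f(y'g)\,dg$$

converges absolutely, is continuous, and has moderate growth. Here $f=f_T\otimes f^T$ with $f^T\neq0$, and $\phi=\phi_T\otimes\phi^T$ with $\phi^T$ neither even nor odd.

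*Step 3: globalization.* The theta map is injective on even functions. So, as $\phi_T$ and $f_T$ vary, both $\phi_T\mapsto\theta_\phi$ and $f_T\mapsto\mathrm{Eis}_f$ are injective.

For $\alpha\in C_c^\infty(\tilde G(\mathbb A_F))$, the functional $\phi_T\mapsto\int\alpha\theta_\phi$ is a smoothed distribution vector. It is therefore the inner product with a vector $v_\alpha$. The orthogonal complement of all the $v_\alpha$ is a closed invariant subspace. By injectivity it has no non-zero smooth vector, so it is zero. Define $v'_{\alpha'}$ in the same way for $I_T(0)$. Then

$$\iint\alpha(y)\alpha'(y')\Psi(y,y')\,dy\,dy'=\langle w,v_\alpha\otimes v'_{\alpha'}\rangle ,$$

so $\Psi\not\equiv0$.

By weak approximation, $\Psi(y,y')\ne0$ for some $y,y'$ with trivial components at $T$. After translating $\phi^T$ and $f^T$, we may assume $\Psi(1,1)\neq0$. Then $\Xi(y)=\Psi(y,y)$ is a non-zero automorphic form on $G$. It is cuspidal because of $h_{v_0}$. Since $h$ is a self-adjoint idempotent,

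$$\int_{[G]}\theta_\phi\,\mathrm{Eis}_f\,\overline\Xi=\|\Xi\|^2\neq0 .$$

Hence some irreducible component $\varphi\in\varrho$ of $\overline\Xi$ satisfies $\int\varphi\,\theta_\phi\,\mathrm{Eis}_f\ne0$. The components of $\varrho$ at $T$ are those prescribed by $h$, up to contragredient.

*Step 4: the $L$-value.* The Shimura-type integral of Gelbart and Piatetski-Shapiro (see [GRS]) unfolds as follows:

$$\int_{[G]}\varphi\,\theta_\phi\,\mathrm{Eis}(f,s)=\int_{U(\mathbb A)\backslash G(\mathbb A)}W_\varphi(g)\,(\omega(g)\phi)(0,\dots,0,1)\,W_{f,s}(g)\,dg
=\frac{L^S(s+\frac12,\varrho\times\tau)}{L^S(2s+1,\tau,\mathrm{Sym}^2)}Z_S(s).$$

The unfolding uses the cuspidality of $\varphi$ only, not that of $\tau$.

In particular $\varrho$ is globally generic. Let $X$ be its functorial lift to $\mathrm{GL}_{2m+1}$ [CKPSS]. It satisfies (1) and (2), and it is cuspidal because $X_{v_0}$ is supercuspidal. By [Ca], $X$ is tempered everywhere, and hence so is $\varrho$.

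Use the Iwasawa decomposition and the standard bounds for tempered Whittaker functions. They bound each local integral in $Z_S(s)$ by a torus integral of $|t_1\cdots t_m|^{\mathrm{Re}\,s+1/2}$ times powers of logarithms, with rapid decay outside $|t_1|\le\dots\le|t_m|\le1$. So $Z_S$ is holomorphic at $s=0$.

The denominator has no zero at $s=0$ [Sh]. Thus $L^S(\frac12,X\times\tau)\neq0$. None of its factors has a pole at $\frac12$, so (3) follows. ∎

## 3. Rankin–Selberg periods of two Eisenstein classes

### 3.1. Notation

Fix $K\subset\mathbb C$ and a totally real field $F$, and put $L=FK$. Identify each archimedean completion of $L$ with $\mathbb C$, compatibly with $K\subset\mathbb C$. Fix $\sigma\in\mathrm{Aut}(\mathbb C)$ that is trivial on the Galois closure of $L$.

Let $\psi$ be a unitary Hecke character of $K$ with $\psi_\infty(z)=(z/\bar z)^{1/2}:=z/\sqrt{z\bar z}$ and $\psi|_{\mathbb A_{\mathbb Q}^\times}=\varepsilon$. We also write $\psi$ for its base change to $L$.

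A *unitary block* is a cuspidal representation of some $\mathrm{GL}_k(\mathbb A_L)$ with the following two properties.

- It is a finite order twist of a conjugate self-dual representation.
- At every archimedean place it has the same parameter $\bigoplus(z/\bar z)^{a_i}$, where the $a_i$ are distinct and lie all in $\mathbb Z$ or all in $\frac12+\mathbb Z$.

Unitary blocks are tempered [Ca]. A *shifted character* is $\xi|\cdot|^t$, where $\xi$ is a unitary block of rank one and $t\in\frac12\mathbb Z$, $t\ge1$. A *block* is a unitary block (for which we put $t=0$) or a shifted character.

Each parameter $a$ of a block gives an *interval* $[a-t,a+t]$. The *parity* of the block is the class of $a+t$ modulo $\mathbb Z$. A *sum* is an isobaric sum of blocks of the same parity. It is *regular* if its intervals are disjoint.

The conjugate ${}^\sigma\Pi$ of a sum is obtained by applying $\sigma$ to the Satake parameters $\alpha$ in parity $0$, and to $\alpha q^{1/2}$ in parity $\frac12$. By Clozel [Cl], it is a sum with the same archimedean component.

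For a Dirichlet series $\mathcal L(s)$, let ${}^\sigma\mathcal L$ be the series with conjugated coefficients. If both are finite and non-zero at $s=0$, put

$$\delta(\mathcal L)=\sigma(\mathcal L(0))/{}^\sigma\mathcal L(0).$$

This is multiplicative in $\mathcal L$. It is unchanged when we remove an Euler factor that is finite and non-zero at $0$.

For sums $\Pi,\Sigma$ of opposite parity, write

$$L(\Pi\times\Sigma)=L^S(\tfrac12,\Pi\times\Sigma),\qquad \delta(\Pi\times\Sigma)=\delta\big(L^S(s+\tfrac12,\Pi\times\Sigma)\big).$$

The conjugate series is that of ${}^\sigma\Pi\times{}^\sigma\Sigma$. The value $L(\Pi\times\Sigma)$ is a product of finite factors, one for each pair of blocks. A factor involving a shifted character is an absolutely convergent Euler product, so it is non-zero.

We call the intervals of $\Pi$ the *red marks*, and the negatives of the intervals of $\Sigma$ the *blue marks*. The pair *interlaces* if the marks are disjoint and their colours alternate along $\mathbb R$.

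### 3.2. The constant $c(\mathcal I)$

Call a regular sum $\mathcal I$ of rank $N$ *cohomological* if its parity is $(N-1)/2$. We realize it as an induced representation, with the exponents $t$ in decreasing order.

The exponents $a+t$ of $z$ and $-a+t$ of $\bar z$ are ordered oppositely. So $\mathcal I_\infty$ is an irreducible generic principal series, with cohomology in an algebraic representation $\mathcal V$. Its lowest non-zero cohomology group has degree $b=[F:\mathbb Q]N(N-1)/2$ and dimension one [BW, III.3.3]. For each archimedean type, fix a generator of this group in the Whittaker model.

Let $\mathcal S_N$ be the locally symmetric space $\mathrm{GL}_N(L)\backslash \mathrm{GL}_N(\mathbb A_L)/\mathbb R_{>0}K_\infty$. Let $H_{\mathcal I}\subset H^b(\mathcal S_N,\mathcal V)$ be the generalized eigenspace for the Hecke eigenvalues of $\mathcal I$.

**Lemma 3.1.** *Eisenstein series give an isomorphism $\mathcal I_f\cong H_{\mathcal I}$.*

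*Proof.* No two blocks are twists of each other by a power of $|\cdot|$. So the numerators of the normalizing factors in the constant terms are entire. The denominators are values at $\mathrm{Re}\,s\ge1$, so they are non-zero. The normalized intertwining operators are holomorphic on the closed positive chamber. Hence the Eisenstein series are holomorphic at our point.

By [Fr], [FS] and strong multiplicity one [JS], $H_{\mathcal I}$ is the degree $b$ cohomology of the space spanned by all Taylor coefficients of these Eisenstein series. The inducing term of the constant term identifies this space with the representation induced from the blocks tensored with $\mathcal P$. Here $\mathcal P$ is the space of polynomial functions on $\mathfrak a_P^G$, for the inducing parabolic $P$.

By [BW, III.3.3], its cohomology in degree $q$ is $\mathcal I_f\otimes H^{q-b}(\mathfrak a,\mathcal P)$. Here $\mathfrak a$ is the Lie algebra of the split part of the archimedean diagonal torus modulo $\mathbb R_{>0}$, acting by translation. For $q=b$ only the constants in $\mathcal P$ contribute. ∎

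The Whittaker coefficient of these Eisenstein series is not identically zero [Sh]. Using the fixed generator, it attaches to each $x\in H_{\mathcal I}$ a Whittaker function $W_x$ on $\mathrm{GL}_N(\mathbb A_{L,f})$.

Define $t_\sigma\in\hat{\mathbb Z}^\times$ by $\sigma(\mathbf e(y))=\mathbf e(t_\sigma y)$, and put $d_N=\mathrm{diag}(t_\sigma^{1-N},\dots,t_\sigma^{-1},1)$. The automorphism $\sigma$ acts on Betti cohomology and maps $H_{\mathcal I}$ onto $H_{{}^\sigma\mathcal I}$. Whittaker functionals on $\mathcal I_f$ are unique up to a scalar (Rodier). So there is $c(\mathcal I)\in\mathbb C^\times$ with

$$W_{\sigma x}(g)=c(\mathcal I)\,\sigma\big(W_x(d_Ng)\big).\tag{3.1}$$

In terms of the usual Whittaker period, $c(\mathcal I)=\sigma(p(\mathcal I))/p({}^\sigma\mathcal I)$.

### 3.3. The period formula

When $\mathcal I$ is cuspidal, formulas of the following kind go back to Mahnkopf and Raghuram; see [Ch], [GL]. We need the case where both representations are Eisenstein.

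**Proposition 3.2.** *Let $\mathcal I,\mathcal J$ be interlacing cohomological sums of ranks $N$ and $N-1$, with $L(\mathcal I\times\mathcal J)\ne0$. Then $L({}^\sigma\mathcal I\times{}^\sigma\mathcal J)\neq0$, and*

$$\delta(\mathcal I\times\mathcal J)=c_\infty\,c(\mathcal I)\,c(\mathcal J)\,\sigma(\omega_{\mathcal J}(t_\sigma)).$$

*Here $\omega_{\mathcal J}$ is the central character, and $c_\infty$ depends only on $\mathcal I_\infty$ and $\mathcal J_\infty$.*

*Proof.* Put $G=\mathrm{GL}_N$ and $H=\mathrm{GL}_{N-1}$, and let $\mathcal M\supset H$ be the mirabolic subgroup of $G$.

*Step 1: two idempotents.* Choose distinct finite places $v_1,v_2$ where $\mathcal I$ and $\mathcal J$ are unramified. Put $J_1=\mathcal M(\mathcal O_{v_1})$ and $J_2={}^t\mathcal M(\mathcal O_{v_2})$.

Let $\Gamma$ be the Gelfand–Graev representation of $\mathcal M$ over the residue field of $v_1$. It is irreducible and has rational character. It has no non-zero vector fixed by the unipotent radical of a standard maximal parabolic of $G$. Let $\mathsf p_1$ be the corresponding rational idempotent for $J_1$. Define $\mathsf p_2$ for $J_2$ in the same way, using transpose-inverse, and put $\mathsf p=\mathsf p_1\mathsf p_2$.

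Let $\mathcal Q$ be the set of maximal parabolics of $G$ of the following two types:

- stabilizers of the span of the first $k$ basis vectors, for $1\le k\le N-1$;
- stabilizers of the span of the first $k$ basis vectors and the last one, for $0\le k\le N-2$.

The unipotent radical $N_Q$ lies in $\mathcal M$ for the first type, and in ${}^t\mathcal M$ for the second.

If a function $\varphi$ on $[G]$ satisfies $\mathsf p\varphi=\varphi$, then its constant terms satisfy

$$\varphi_Q(g)=0\quad\text{for }Q\in\mathcal Q\text{ and }g_{v_i}\in H(L_{v_i})J_i\ \ (i=1,2).\tag{3.2}$$

To see this for the first type, use the Iwasawa decomposition of $H$ to write $g_{v_1}=qk$, with $q\in Q$ and $k\in J_1$. As a function of $k$, the constant term is $\Gamma$-isotypic and left $N_Q(\mathcal O_{v_1})$-invariant. It is therefore zero. For the second type use $v_2$. The same argument shows that all standard constant terms of $\varphi$ vanish on $\mathcal M(\mathbb A_L)$.

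A Siegel set of $H$ is covered by Siegel sets of $G$ for $N$ different Borel subgroups, obtained by inserting the last basis vector at each possible position. Their maximal parabolics belong to $\mathcal Q$. When $h\to\infty$ in $[H]$, the largest simple root grows at least like a fixed positive power of the height of $h$. So (3.2) and [MW, I.2.10] give:

(3.3) *If $\varphi=\mathsf p\varphi$ has uniform moderate growth, then $\varphi$ and its derivatives decay rapidly on $[H]$.*

*Step 2: a rational pairing.* Work at a neat level normalized by $J_1\times J_2$. Let $j:\mathcal S_N\to\hat{\mathcal S}$ be the reductive Borel–Serre compactification. Let $\partial\subset\hat{\mathcal S}$ be the union of the closed boundary strata indexed by the pairs $(Q,g_f)$ in (3.2). It is stable under $J_1\times J_2$.

Let $\mathcal Z$ be the quotient of $[H]$ by its archimedean maximal compact subgroup and by the level. By the description of Siegel sets above, $\mathcal Z\to\hat{\mathcal S}\setminus\partial$ is proper.

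The special differential forms of [GHM, §13] give a complex of fine sheaves on $\hat{\mathcal S}$ that represents $Rj_*\mathcal V$. Near each stratum they are invariant under the unipotent radical and under the geodesic action. In particular they have uniform moderate growth, and they equal their constant terms near the boundary.

By (3.2), $\mathsf p$ kills every germ of a special form along $\partial$. Hence $\mathsf pH^*(\partial,Rj_*\mathcal V)=0$, and we obtain a $\sigma$-equivariant map

$$\mathsf pH^*(\mathcal S_N,\mathcal V)\cong\mathsf pH^*(\hat{\mathcal S},\partial;Rj_*\mathcal V)\to H_c^*(\mathcal Z,\mathcal V).$$

Interlacing gives a non-zero rational $H$-invariant pairing between the two coefficient systems. The two bottom degrees add up to $\dim\mathcal Z$. Cup product and integration therefore give a $\sigma$-equivariant pairing $\Phi(x,y)$, for $x\in\mathsf pH_{\mathcal I}$ and $y\in H_{\mathcal J}$.

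We may compute $\Phi$ with the Eisenstein representative of $x$. Indeed, by [Bo] it differs from a $\mathsf p$-invariant special representative by $d\beta$, where $\beta=\mathsf p\beta$ has uniform moderate growth. By (3.3) and Stokes' theorem, $d\beta$ contributes zero.

*Step 3: unfolding.* Insert $|\det|^s$ in the integral. The result is entire in $s$ by (3.3). The forms representing $x$ are cuspidal on $\mathcal M(\mathbb A_L)$, so they have the usual Whittaker expansion there. For $\mathrm{Re}\,s\gg0$ the usual unfolding gives

$$z_\infty(s)Z(s;x,y),\qquad Z(s;x,y)=\int_{U_H(\mathbb A_f)\backslash H(\mathbb A_f)}W_x(h)\,W_y(\epsilon h)\,|\det h|^s\,dh .$$

Here $\epsilon=\mathrm{diag}(1,-1,1,\dots)$, the measure is rational, and $z_\infty$ depends only on the archimedean types.

The factor $L_\infty(\frac12,\mathcal I\times\mathcal J)$ is finite, because all exponents are non-negative. Jin–Liu–Sun [JLS, Theorem 1.6(b)] prove that the normalized archimedean modular symbol is non-zero for every pair of generic cohomological representations with balanced coefficients. Hence $z_\infty(0)\in\mathbb C^\times$.

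*Step 4: test vectors.* Take spherical vectors outside $S$. At the finite places of $S$ other than $v_1,v_2$, use the Kirillov model to make the local integral a non-zero constant.

At $v_1$, a diagonal left translation lets us assume that $\mathbf e$ has conductor the maximal ideal. This changes the local integral by a monomial in $q^{-s}$. Let $K(1)$ be the principal congruence subgroup. Choose a Whittaker function whose restriction to $\mathcal M$ is non-zero, is right invariant under $\mathcal M\cap K(1)$, and is supported on $U(\mathcal M\cap K(1))$. This restriction is $\Gamma$-isotypic, so applying $\mathsf p_1$ does not change it.

The unramified principal series $\mathcal J_{v_1}$ has a $K(1)$-fixed Whittaker function that is non-zero at $1$: take a section supported in the big cell. With these choices the local integral is a non-zero monomial.

At $v_2$, make the same choice after transpose-inverse, and apply the local functional equation [JPSS]. The Satake parameters of $\mathcal I\times\mathcal J$ have absolute value $q^{-t}$ with $t=0$ or $t\ge1$. So the $\gamma$-factor is finite and non-zero at $\frac12$.

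Thus $Z(s;x,y)=\nu(s)L^S(s+\frac12,\mathcal I\times\mathcal J)$, where $\nu$ is a product of rational functions of the $q_v^{-s}$ and $\nu(0)\in\mathbb C^\times$. By (3.1) and the substitution $h\mapsto d_N^{-1}h$,

$$Z(s;\sigma x,\sigma y)=c(\mathcal I)c(\mathcal J)\,\sigma(\omega_{\mathcal J}(t_\sigma))\,{}^\sigma Z(s;x,y).$$

The identity $\sigma(\Phi(x,y))=\Phi(\sigma x,\sigma y)$ now proves the proposition, with $c_\infty=z_\infty(0)/\sigma(z_\infty(0))$. ∎

## 4. Comparison of periods

A *probe* is a unitary block $(X\eta)_L\otimes\psi^j$, with $X$ and $\eta$ as in Proposition 2.1. The base change is cuspidal because the rank is odd. A probe has a *central* parameter $j/2$ and $2m$ *outer* parameters $j/2\pm x_i$.

Given finitely many unitary blocks $\tau$, apply Proposition 2.1 to the constituents of the automorphic inductions of the $\tau\psi^j$. This gives a probe with all of the following properties:

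- its central parameter is prescribed;
- its outer parameters are as large and as widely spaced as we like;
- its central value against every $\tau$ in the list is non-zero.

**Lemma 4.1.** *Take finitely many disjoint red and blue intervals, with endpoints of one parity for red and of the other for blue. For each colour, take a finite list of unitary blocks of that parity. Then there are a red sum $A$ and a blue sum $B$ with the following properties.*

1. *The marks of $A$ and $B$, together with the given intervals, are disjoint and alternate. There are $N\ge2$ red and $N-1$ blue ones, and the red parity is $(N-1)/2$.*
2. *$L(A\times B)\neq0$, and $A$ and $B$ have non-zero central values against all listed blocks of the other colour.*

*Proof.* Suppose two consecutive intervals have the same colour and are at distance less than 3. Between them lies a point of the other parity. Insert a probe of the other colour with its central mark at that point. Put its outer marks beyond all existing marks, spaced at least 3 apart and at least 3 from those marks. Require non-vanishing against all unitary blocks of the opposite colour that are listed or already inserted.

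Each insertion removes one short gap and creates none, so the process stops. Every remaining gap between marks of the same colour has length at least 3. It therefore contains the mark of a shifted character $\psi^j|\cdot|$ of the other colour, which we insert. Finally, add shifted characters at the two ends to obtain (1). ∎

Now let $\Pi,\Pi'$ be regular sums of conjugate self-dual unitary blocks, with the same $n$ parameters. The quotient of their central characters is conjugate self-dual and trivial at infinity. It is therefore trivial on $\mathbb A_F^\times$, and in particular on $t_\sigma$.

The parameters cut $\mathbb R$ into open chambers $I_0,\dots,I_n$. Call a regular sum $\Sigma$ of the opposite parity *admissible* if each of its blue marks lies in a chamber and $L(\Pi\times\Sigma)L(\Pi'\times\Sigma)\neq0$.

**Theorem 4.2.** *There are $\rho_0,\dots,\rho_n\in\mathbb C^\times$, with $\rho_0\rho_n=1$, such that for every admissible $\Sigma$ the ratio below is defined and*

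$$R(\Sigma):=\frac{\delta(\Pi\times\Sigma)}{\delta(\Pi'\times\Sigma)}=\prod_{k}\rho_k^{m_k}.$$

*Here $m_k$ is the number of marks of $\Sigma$ in $I_k$.*

*Proof. Step 1: moving marks.* Let $\Sigma_1,\Sigma_2$ be admissible of the same rank. Suppose that, for each $i$, the $i$-th marks of both lie in a closed interval $T_i$ inside a chamber, and that the $T_i$ are disjoint. We claim that $R(\Sigma_1)=R(\Sigma_2)$.

Take the $T_i$ minimal. Apply Lemma 4.1 to the parameters of $\Pi$ and the intervals $T_i$, listing all unitary blocks of $\Pi,\Pi',\Sigma_1,\Sigma_2$. Proposition 3.2 then applies to the four pairs $(\Pi\boxplus A,\Sigma_i\boxplus B)$ and $(\Pi'\boxplus A,\Sigma_i\boxplus B)$. It shows that all the conjugate $L$-values are non-zero, and that

$$R(\Sigma_i)R(B)=c(\Pi\boxplus A)/c(\Pi'\boxplus A)\qquad(i=1,2).\tag{4.1}$$

This proves the claim. Taking $\Sigma_1=\Sigma_2$ shows that $R$ is defined on every admissible sum.

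*Step 2: the outer chambers.* By Step 1, $R$ is constant on shifted characters with mark in $I_0$, and likewise for $I_n$. Call these constants $\rho_0$ and $\rho_n$.

Take $A$ and $B$ as above, with $\Sigma_i$ empty. Form $B^+$ by adding to $B$ one shifted character beyond each end. Then $B^+$ has rank $N+1$ and interlaces $\Pi\boxplus A$. Apply Proposition 3.2 with $B^+$ as the larger representation. The central characters cancel, and we get

$$R(B^+)=c(\Pi\boxplus A)/c(\Pi'\boxplus A)=R(B).$$

Hence $\rho_0\rho_n=1$.

*Step 3: probes.* We use only admissible probes $Y$ whose marks are at least 3 apart, and whose outer marks lie half in $I_0$ and half in $I_n$, at distance at least 3 from the red marks. Let $Y^\flat$ be the sum of shifted characters $\psi^j|\cdot|$ centred at the outer marks of $Y$. Then $R(Y^\flat)=1$ by Step 2.

Let $Y,Y'$ have central marks $b,b'$ in the same chamber. If their outer marks are far from each other and from the segment $[b,b']$, Step 1 gives

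$$R(Y)=R(Y\boxplus Y'^\flat)=R(Y'\boxplus Y^\flat)=R(Y').$$

In general we reach the same conclusion by passing through two further probes, at $b$ and at $b'$, with much larger outer marks. So $R(Y)$ depends only on the chamber $I_k$ containing the central mark. Call this value $\rho'_k$.

Now let $\Sigma$ be admissible. Choose a probe $Y_i$ at an endpoint of each mark of $\Sigma$, with all outer marks far from each other and from the marks of $\Sigma$. Step 1 gives

$$R(\Sigma)=R\big(\Sigma\boxplus(\boxplus_iY_i^\flat)\big)=R(\boxplus_iY_i)=\prod_k\rho_k'^{\,m_k}.$$

Taking $\Sigma$ to be a shifted character shows that $\rho'_0=\rho_0$ and $\rho'_n=\rho_n$. ∎

Theorem 2 is the equality $R(\Sigma)=R(\Sigma')$ for $F=\mathbb Q$. Algebraicity follows because the representations have finitely many conjugates.

Let $\mathcal C_n$ be the set of sums of conjugate self-dual unitary blocks with parameters $\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$. These sums are cohomological.

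**Proposition 4.3.** *For $\Pi,\Pi'\in\mathcal C_n$ we have $c(\Pi)/c(\Pi')=\rho_1\cdots\rho_{n-1}$.*

*Proof.* Apply Lemma 4.1 with no blue intervals. Only blue probes are inserted, so $A=\boxplus_i\,\xi_i|\cdot|$ is a sum of shifted characters. By adding marks at the ends, arrange that $A$ has equally many marks on each side of $\Pi$. Then $B$ has one mark in each bounded chamber, and equally many marks in $I_0$ and $I_n$. By (4.1) and Theorem 4.2,

$$c(\Pi\boxplus A)/c(\Pi'\boxplus A)=\rho_1\cdots\rho_{n-1}.\tag{4.2}$$

We remove $A$ by Mahnkopf's argument (cf. [GL], [Ch]). View $\mathcal I=\Pi\boxplus A$ as induced from $\bigotimes\xi_i|\cdot|\otimes\Pi$ on a parabolic $Q$. Restrict $H_{\mathcal I}$ to the Borel–Serre face of $Q$, apply Kostant's theorem, and project to the Hecke eigenspace of the inducing representation in the cohomology of the Levi subgroup.

These maps are $\sigma$-equivariant. They send an Eisenstein class to the inducing term of its constant term, multiplied by a non-zero archimedean constant. Regard $x\in\mathcal I_f$ as a function with values in $\Pi_f=H_\Pi$. It follows that

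$$(\sigma x)(g)=c_1\,\sigma(x(g)),$$

with $c_1$ independent of $\Pi\in\mathcal C_n$.

Take $x$ spherical outside $S$ and supported in the big cell at the finite places of $S$. By Shahidi's formula [Sh],

$$W_x(1)=c_2\prod_iL^S(2,\xi_i\times\Pi^\vee)^{-1}\int W_{x(wu)}(1)\,\mathbf e^{-1}(u)\,du,$$

where $w$ represents the big cell and $c_2$ is independent of $\Pi$. The integral is a finite sum.

The $\mathrm{GL}_n$-component of $wd_Nw^{-1}$ is $d_n$ times a power of $t_\sigma$. The central characters of all members of $\mathcal C_n$ agree on $t_\sigma$. Comparing (3.1) for $\mathcal I$ and for $\Pi$ therefore gives

$$c(\Pi\boxplus A)=c_3\,c(\Pi)\prod_i\delta\big(\Pi^\vee\times\xi_i|\cdot|^{3/2}\big),$$

with $c_3$ independent of $\Pi$.

Apply Theorem 4.2 to the pair $(\Pi^\vee,\Pi'^\vee)$. The marks of the $\xi_i|\cdot|^{3/2}$ lie in the two outer chambers, equally many in each. So the last product is the same for $\Pi$ and $\Pi'$. The proposition now follows from (4.2). ∎

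## 5. Asai values

For $\Pi\in\mathcal C_n$, the function $L^S(s,\Pi,\mathrm{As}^{(-1)^n})$ is finite and non-zero at $s=1$. Put

$$\mathrm{as}(\Pi)=\delta\big(L^S(s+1,\Pi,\mathrm{As}^{(-1)^n})\big),\qquad e(\Pi)=\mathrm{as}(\Pi)/c(\Pi).$$

We use two published results.

**(A)** For cuspidal $\Pi\in\mathcal C_n$, the quotient $L^S(1,\Pi,\mathrm{As}^{(-1)^n})/(a(\Pi_\infty)p(\Pi))$ is equivariant under automorphisms fixing the Galois closure of $L$. Here $a(\Pi_\infty)$ is an archimedean constant. This is the theorem of Grobner–Harris–Lapid [GHL], in the form [GL, Theorem 1.42]. As the constant is left undetermined, it needs no regularity or global non-vanishing hypothesis. In our notation, *$e$ is constant on the cuspidal members of $\mathcal C_n$.*

**(B)** The Ichino–Ikeda formula [BCZ, Theorem 1.1.6.1]. Let $\mathbf W\subset\mathbf V$ be Hermitian spaces of dimensions $n-1$ and $n$. Let $\varphi$ and $\varphi^\vee$ lie in an everywhere tempered cuspidal representation of $U(\mathbf V)\times U(\mathbf W)$ and in its dual. Suppose the base change $\Pi\otimes\Sigma$ is generic. Then, with Tamagawa measures and for an integer $\beta$ depending on the number of cuspidal summands,

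$$\int_{[U(\mathbf W)]}\!\varphi\int_{[U(\mathbf W)]}\!\varphi^\vee=\frac{2^{-\beta}\prod_{i=1}^nL_F^S(i,\varepsilon^i)\;L(\Pi\times\Sigma)}{L^S(1,\Pi,\mathrm{As}^{(-1)^n})\,L^S(1,\Sigma,\mathrm{As}^{(-1)^{n-1}})}\int_{U(\mathbf W)(F_S)}\langle h\varphi,\varphi^\vee\rangle\,dh .$$

Call $\Pi\in\mathcal C_n$ *definite* if it is the base change of an automorphic representation of a totally definite unitary group. That representation is trivial at infinity and tempered everywhere [KMSW].

**Lemma 5.1.** *Let $n\ge2$, and let $\Pi\in\mathcal C_n$ be definite. Then there is a definite cuspidal $\Sigma\in\mathcal C_{n-1}$ with $e(\Pi)e(\Sigma)=\kappa_n$, where $\kappa_n$ is independent of $\Pi$.*

*Proof.* We use the Burger–Sarnak argument of [Pr]. Let $\pi$ on $U(\mathbf V)$ have base change $\Pi$, and let $v$ be a split place. By the Kirillov model, the restriction of $\pi_v$ to $\mathrm{GL}_{n-1}$ has a non-zero vector in a supercuspidal Bernstein component. By weak approximation, some form in $\pi$ with this local vector is non-zero at $1$.

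Its restriction to $U(\mathbf W)$ pairs non-trivially with an automorphic representation that is supercuspidal at $v$. The base change $\Sigma$ of that representation is cuspidal and definite. By (B), $L(\Pi\times\Sigma)\ne0$.

The forms in (B) are now functions on finite sets. Give the archimedean groups volume one. Then compact open subgroups have rational volume, because the Tamagawa numbers are rational. Applying $\sigma$ to the values of the forms gives forms with base change ${}^\sigma\Pi\otimes{}^\sigma\Sigma$. So the left side of (B) is $\sigma$-equivariant.

The local integral is also equivariant. By the Cartan decomposition and Casselman's asymptotics, it is a finite sum of polynomial-times-geometric series. These converge both for the representation and for its conjugate, and their sums are given by the same rational expressions.

Hence $\delta(\Pi\times\Sigma)/(\mathrm{as}(\Pi)\,\mathrm{as}(\Sigma))$ is independent of $\Pi$ and $\Sigma$. By Proposition 3.2, so is $\delta(\Pi\times\Sigma)/(c(\Pi)c(\Sigma))$. ∎

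Put $S_n'=\boxplus_{i=0}^n\psi^{n-2i}\in\mathcal C_{n+1}$.

**Proposition 5.2.** *Suppose that $\psi_v$ has order greater than $2n+2$ at some finite place $v$ of $F$ that does not split in $L$. Then $e(\Pi)=e(S'_n)$ for every cuspidal $\Pi\in\mathcal C_{n+1}$.*

*Proof.* The case $n=0$ is (A), so assume $n\geq1$.

For $k=n,n+1$, the summands of $S'_k$ remain distinct at $v$. So the global component group of the parameter maps isomorphically onto the local one at $v$. At the archimedean places choose the trivial representation of the compact form. At the finite places other than $v$ choose the trivial character of the component group. At $v$ choose the character that makes the product of all the local characters trivial. The multiplicity formula [KMSW, Theorem 1.7.1] shows that $S_k'$ is definite.

Lemma 5.1, applied to $S'_{n+1}$, gives a definite cuspidal $\Pi^*\in\mathcal C_{n+1}$. Apply the lemma again, to $\Pi^*$ and to $S'_n$. The two resulting members of $\mathcal C_n$ are cuspidal, so they have the same $e$ by (A). Hence $e(S_n')=e(\Pi^*)$. This equals $e(\Pi)$, again by (A). ∎

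## 6. A tensor product

Fix $E$ and $K$ as in Theorem 1. Fix $m$ such that $p=2m+1\ge5$ is prime. Fix $x_1,\dots,x_m$ as in Proposition 2.1, with all gaps at least 3.

**Proposition 6.1.** *Given any number field, there are odd primes $\ell_1,\ell_2$ and a totally real Galois extension $F_0/\mathbb Q$, linearly disjoint from the given field, with the following property. Let $F\subset F_0$ with $\mathrm{Gal}(F_0/F)$ solvable, and put $L=FK$. Then $E_F$ corresponds to a cuspidal representation $\pi_F$. Moreover, let $X$ satisfy (1) and (2) of Proposition 2.1, where $T_0$ is the set of places above $\ell_1\ell_2$. Then the tensor product $\pi_L\boxtimes X_L$ is cuspidal automorphic.*

*Proof.* We use the following case of [BLGGT, Theorem 4.2.1 and Lemma 1.4.3].

> Let $L_0$ be a CM field, and let $\ell\ge2(n+1)$ be unramified in $L_0$. Take two regular polarized $n$-dimensional $\ell$-adic representations of $G_{L_0}$ with the same multiplier. Suppose they are crystalline above $\ell$, with Hodge–Tate weights in an interval of length at most $\ell-2$. Suppose they have the same reduction, and that it is irreducible on $G_{L_0(\zeta_\ell)}$. If one is automorphic, so is the other.

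Choose $E_0/\mathbb Q$ with complex multiplication by a field $K_0\neq K$. Choose large distinct primes $\ell_1,\ell_2>\max(4p+2,\,2x_1+3)$ with the following properties:

- they are unramified in $K$, and $E$ and $E_0$ have good reduction at them;
- $\ell_i\not\equiv0,\pm1\pmod p$;
- $E[\ell_1]$ is absolutely irreducible over $K(\zeta_{\ell_1})$, and $E_0[\ell_2]$ is absolutely irreducible over $K(\zeta_{\ell_2})$.

The field $\mathcal K=KK_0(E[\ell_1\ell_2],E_0[\ell_2])$ then has degree prime to $p$.

Consider the geometrically connected curve that classifies elliptic curves $E_1$ with symplectic isomorphisms $E_1[\ell_1]\cong E[\ell_1]$ and $E_1[\ell_2]\cong E_0[\ell_2]$. The curve $E$ gives a real point and a point over a 2-adic completion of $\mathcal K$. It also gives a point of good reduction over an unramified extension of $\mathbb Q_{\ell_1}$. The curve $E_0$ gives such a point at $\ell_2$.

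Moret-Bailly's theorem, in the form [BLGGT, Proposition 3.1.1], gives a point $E_1$ over a totally real Galois field $F_0$ such that:

- $F_0$ is linearly disjoint from the compositum of $\mathcal K$ and the given field;
- $\ell_1$ and $\ell_2$ are unramified in $F_0$, and $E_1$ has good reduction above them;
- the local degree of $F_0$ at 2 is prime to $p$.

Put $L_0=F_0K$, and let $r_{X,\ell}$ be the Galois representation attached to $X$. By local-global compatibility [Ca], its restriction at $v_0$ is a twist of $\phi_0$.

The reduction of $\phi_0$ is irreducible of prime dimension $p$, and its projective image has order divisible by $p$. By Clifford's theorem, it remains irreducible on every normal subgroup of index prime to $p$. Hence $\bar r_{X,\ell_i}$ is irreducible on $G_{F_0\mathcal K}$.

That group acts trivially on $E[\ell_1]$ and on $E_0[\ell_2]$. It follows that $E[\ell_1]\otimes\bar r_{X,\ell_1}$ and $E_0[\ell_2]\otimes\bar r_{X,\ell_2}$ are irreducible over $L_0(\zeta_{\ell_1})$ and $L_0(\zeta_{\ell_2})$ respectively.

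Over $L_0$, the representation $H^1(E_0)\otimes r_X$ is automorphic, by base change and induction from $L_0K_0$. The lifting theorem at $\ell_2$ shows that $H^1(E_1)\otimes r_X$ is automorphic. The theorem at $\ell_1$ then gives the same for $H^1(E)\otimes r_X$.

Solvable descent [BLGGT, Lemma 2.2.2] gives the assertion over $L$. The same argument with $r_X$ omitted, followed by descent to $F$, shows that $E_F$ is modular. ∎

## 7. Proof of Theorem 1

Fix $r$. We make the following choices, in this order.

1. Choose $m\ge(4r+1)(r+1)(r+2)$ with $2m+1$ prime.
2. Choose the $x_i$ with gaps at least $\max(C(m),3r)$.
3. Choose $\ell_1,\ell_2,F_0$ by Proposition 6.1.
4. Choose a prime that splits completely in $F_0$ and is inert in $K$. Twist $\psi$ by a ring class character so that its component at this prime has order greater than $2r+2$.

This order is possible because $C(m)$ does not depend on the field.

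Let $\sigma\in\mathrm{Aut}(\mathbb C/F_0K)$. Let $F\subset F_0$ with $\mathrm{Gal}(F_0/F)$ solvable, and put $L=FK$. By Newton–Thorne [NT], all symmetric powers of $\pi_F$ are cuspidal automorphic. Put $S_n=\mathrm{Sym}^n\pi_L$. Since $E$ has no complex multiplication, $S_n$ is a cuspidal member of $\mathcal C_{n+1}$.

### Step 1: a recursion

Apply Proposition 2.1 to the automorphic inductions of the $S_a\psi^j$, for $0\le a\le r$ and $|j|\le2r$. Take $T_0$ as in Proposition 6.1. We obtain $Y=(X\eta)_L$ such that all the values $L^S(\frac12,S_a\times Y\psi^j)$ in this range are non-zero. By Proposition 6.1, $S_1\boxtimes Y$ is a unitary block.

For $0\le n\le r$, with $n+j$ odd and $n+|j|\le2r$, put

$$R_n(j)=\frac{\delta(S_n\times Y\psi^j)}{\delta(S_n'\times Y\psi^j)}.$$

Apply Theorem 4.2 to $(S_n,S_n')$. It shows that $R_n(j)$ is the constant $\rho_k$ of the chamber containing $-j/2$. In particular $R_0(j)=1$, and there are $u,\lambda\in\mathbb C^\times$ with

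$$R_1(0)=u,\qquad R_1(j)=\lambda^{\mathrm{sgn}\,j}\quad(j\ne0).$$

Let $1\le n<r$, $j\equiv n\pmod2$ and $n+1+|j|\le2r$. Consider

$$\Sigma=S_1\boxtimes Y\psi^j,\qquad\Sigma'=Y\psi^{j+1}\boxplus Y\psi^{j-1}.$$

These sums are admissible for $(S_n,S_n')$ and have the same marks. By Theorem 4.2,

$$\frac{\delta(S_n\times\Sigma)}{\delta(S'_n\times\Sigma')}=\frac{\delta(S_n\times\Sigma')}{\delta(S'_n\times\Sigma')}\cdot\frac{\delta(S'_n\times\Sigma)}{\delta(S'_n\times\Sigma')}.$$

Now use the identity $\mathrm{Sym}^n\otimes\mathrm{Sym}^1=\mathrm{Sym}^{n+1}\oplus\mathrm{Sym}^{n-1}$ on the Euler products. The equation becomes

$$R_{n+1}(j)\,R_{n-1}(j)=R_n(j+1)\,R_n(j-1)\prod_{i=0}^nR_1(j+n-2i).\tag{7.1}$$

Put $f_n(j)=\max\big(0,\tfrac14((n+1)^2-j^2)\big)$. For $j\equiv n\pmod 2$,

$$f_{n+1}(j)+f_{n-1}(j)-f_n(j+1)-f_n(j-1)=\begin{cases}1&|j|\le n,\\0&|j|>n.\end{cases}$$

The right side is the exponent of $u$ in the last product of (7.1). By induction,

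$$R_n(j)=u^{f_n(j)}\lambda^{g_n(j)},$$

where $g_n$ is an odd integer-valued function of $j$.

The bounded chambers correspond to $j=1-n,3-n,\dots,n-1$. So the powers of $\lambda$ cancel in the product over these chambers. Propositions 5.2 and 4.3 give, for $0\le n\le r$,

$$\frac{\mathrm{as}(S_n)}{\mathrm{as}(S'_n)}=\frac{c(S_n)}{c(S'_n)}=u^{\sum_{k=1}^nk(n+1-k)}=u^{n(n+1)(n+2)/6}.\tag{7.2}$$

### Step 2: extracting one symmetric power

Let $\pi'$ be the automorphic induction of $\psi$ to $\mathbb Q$. It has trivial central character, and $S_n'=\mathrm{Sym}^n\pi'_L$. The decomposition of the symmetric and exterior squares of $\mathrm{Sym}^n$ gives

$$L^S(s,S_n,\mathrm{As}^{(-1)^{n+1}})=\prod_{k=0}^nL^S(s,\mathrm{Sym}^{2k}\pi_F\otimes\varepsilon^{k+1}),$$

and the same formula holds for $S'_n$ and $\pi'$. Put

$$\Lambda_k(F)=\frac{\delta\big(L^S(s+1,\mathrm{Sym}^{2k}\pi_F\otimes\varepsilon^{k+1})\big)}{\delta\big(L^S(s+1,\mathrm{Sym}^{2k}\pi'_F\otimes\varepsilon^{k+1})\big)}.$$

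Dividing (7.2) for $n=k$ by (7.2) for $n=k-1$ gives $\Lambda_k(F)=u^{k(k+1)/2}$ for $1\le k\le r$. Hence

$$\Lambda_r(F)=\Lambda_1(F)^{r(r+1)/2}.\tag{7.3}$$

### Step 3: descent to $\mathbb Q$

By Solomon's induction theorem, the trivial character of $\mathrm{Gal}(F_0/\mathbb Q)$ equals $\sum_Hn_H\,\mathrm{Ind}_H1$, with $n_H\in\mathbb Z$ and each $H$ solvable. All the $L$-values in (7.3), and their conjugates, are finite and non-zero. So Artin formalism gives $\Lambda_k(\mathbb Q)=\prod_H\Lambda_k(F_0^H)^{n_H}$. Therefore (7.3) also holds for $F=\mathbb Q$.

### Step 4: the periods

Over $\mathbb Q$ we have

$$L^S(s,\mathrm{Sym}^{2k}\pi'\otimes\varepsilon^{k+1})=L^S(s,\varepsilon)\prod_{j=1}^kL^S(s,\psi^{2j}).$$

Put $\varpi=\sigma(2\pi i)/(2\pi i)$. By the class number formula, $L(1,\varepsilon)\in2\pi i\,K^\times$.

Deligne's conjecture is known for Hecke characters of $K$, by work of Damerell, Goldstein–Schappacher and Blasius; see [Bl] and [Ha1, §1]. It says that $L^S(1,\psi^{2j})/(2\pi i)$ equals a CM period, equivariantly under $\mathrm{Aut}(\mathbb C/K)$. This period is multiplicative in the character. Thus there is $y\in\mathbb C^\times$ with

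$$\delta(L^S(s+1,\psi^{2j}))=\varpi\,y^j\qquad(j\ge1).$$

The denominator of $\Lambda_k(\mathbb Q)$ is therefore $\varpi^{k+1}y^{k(k+1)/2}$.

The Dirichlet series in the numerator has rational coefficients. Up to rational Euler factors, its value at $s=0$ is

$$\mathcal L_k=L(k+1,\mathrm{Sym}^{2k}E\otimes\varepsilon^{k+1}).$$

The number $y$ cancels in (7.3). What remains says that $\sigma$ fixes

$$\frac{\mathcal L_r}{(2\pi i)^{r+1}}\Big(\frac{(2\pi i)^2}{\mathcal L_1}\Big)^{r(r+1)/2}.$$

We have $2\pi i\in\pi\sqrt D\,K^\times$. We also have $\mathcal L_1\in\pi V_E\,\mathbb Q^\times$, by the Rankin–Shimura formula for the Petersson norm and the modular parametrization of $E$. So the number in Theorem 1 is fixed by $\mathrm{Aut}(\mathbb C/F_0K)$.

That number is real and non-zero, so it lies in $F_0^\times$. Repeat the argument with a second field from Proposition 6.1, linearly disjoint from $F_0$. The number lies in both fields, and hence in $\mathbb Q^\times$. ∎
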